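# On asymptotic stability of ion-acoustic solitary waves in the class of entropy solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the one-dimensional Euler–Poisson system for isothermal ions and Boltzmann electrons. Its solitary waves are saddle points of infinite index of the energy, and smooth solutions can form shocks. Their nonlinear stability was known only under the assumption that the solution stays close to the wave forever. We remove this assumption: spectral stability implies orbital and asymptotic stability, for every entropy solution that starts near the wave in $L^2\cap L^\infty$. This covers all small waves, at every ion temperature. At large ion temperature we also prove spectral stability far from the KdV regime, up to 99% of the height of the limiting peaked wave. The proof couples a virial estimate for the perturbation with an estimate for a regularized transformed variable, and uses a new upper bound on the density that is uniform in time.

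## 1. Introduction

### 1.1. Setting

Ions of density $n$, velocity $u$ and temperature $K>0$, in a bath of Boltzmann electrons, obey
$$n_t+(nu)_{\mathsf x}=0,\qquad (nu)_t+(nu^2+Kn)_{\mathsf x}=-n\phi_{\mathsf x},\qquad -\phi_{\mathsf{xx}}=n-e^\phi .\tag{1.1}$$
We use the mass coordinate $dx=n\,d\mathsf x-nu\,dt$, which gives an equivalent problem for weak solutions away from vacuum [28]. With $v=1/n$, $p(v)=K/v$, $\rho=e^\phi$ and $E=-\phi_{\mathsf x}$, the system becomes
$$v_t=u_x,\qquad u_t+p(v)_x=E,\qquad \phi_x=-vE,\qquad E_x=1-v\rho .\tag{1.2}$$
Note that $E=-(\rho-\frac12E^2)_x$. Smooth solutions conserve the energy and the momentum
$$\int\Big(\tfrac12u^2+K(v-1-\log v)+v\big(\tfrac12E^2+\phi e^\phi-e^\phi+1\big)\Big),\qquad \int (v-1)u .$$

If $v-1\in L^2$ and $v,1/v$ are bounded, the last two equations of (1.2) have a unique solution $(\phi,E)\in H^1$, by convex minimization. An *entropy solution* is a distributional solution with the following properties:

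- $(v-1,u)\in C([0,\infty);L^2)$, and $v,1/v,u$ are bounded on bounded time intervals;
- $h_t+f_x\le h_uE$ for every convex entropy $h$ of the $p$-system, with flux $f$.

Global entropy solutions were constructed by Cordier and Peng [6]. Appendix B gives the version suited to this definition: they exist whenever $(v-1,u)(0)\in L^1\cap BV$ and $\inf v(0)>0$. Weak solutions are needed, since gradients can blow up [1].

The solitary waves of (1.1) go back to Sagdeev [27]. For $c$ in an interval $(\sqrt{1+K},c_K)$ there is a smooth, even, exponentially decaying profile $Q_c=(v_c-1,u_c)$ travelling at speed $c$; see [5, 3]. It depends smoothly on $c$ and satisfies
$$u_c=c(1-v_c),\quad \Big(c^2-\frac K{v_c^2}\Big)v_c'=E_c,\quad \phi_c=\frac{c^2}2(1-v_c^2)+K\log v_c,\quad \frac{\sqrt K}c<v_c<1.\tag{1.3}$$

Linear stability of small waves was proved by Haragus and Scheel [15] for $K=0$, and by Bae and Kwon [4] for $K>0$. The closest nonlinear result is due to Bae, Cuccagna and Maeda [2]. They obtain convergence to a solitary wave on the condition that the solution remains near the wave for all time. As far as we know, orbital stability has remained open at every amplitude.

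For an interval $I$, define the energy distance by $d_I(V,U)^2=\int_I\big(U^2+\min(V^2,|V|)\big)$.

**Theorem 1.1.** *Let $Q_{c_0}$ satisfy the spectral condition (S) of Section 2.1. This is the case if either*

*(a) $K>0$ is arbitrary and $c_0-\sqrt{1+K}>0$ is small enough; or*

*(b) $\omega_0\le c_0^2-K\le1.3333$, where $\omega_0>1$ is arbitrary and $K\ge K_0(\omega_0)$.*

*Then there are $C,\delta_0>0$ with the following property. For every entropy solution with*
$$\|(v-1,u)(0)-Q_{c_0}\|_{L^2\cap L^\infty}\le\delta,\qquad 0<\delta\le\delta_0,$$
*there are a speed $c_+$ with $|c_+-c_0|\le C\delta$ and a $C^1$ shift $X(t)$ with $X'(t)\to c_+$, such that*
$$\sup_{t\ge0}\ d_{\mathbb R}\big((v-1,u)(t,\cdot+X(t))-Q_{c_+}\big)\le C\delta,\tag{1.4}$$
$$\lim_{t\to\infty}d_{(-Y,\infty)}\big((v-1,u)(t,\cdot+X(t))-Q_{c_+}\big)=0\quad\text{for every }Y>0.\tag{1.5}$$

The theorem needs no spatial decay beyond $L^2$, no bound on the total variation, and no uniqueness of entropy solutions.

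In case (a), condition (S) comes from [4]. In case (b) it is new. As $K\to\infty$, the rescaled waves converge to a family indexed by $c^2-K\in(1,\frac43)$, which ends in a peaked wave. The value $1.3333$ corresponds to more than 99% of the height of that wave.

We do not decide (S) for large waves at moderate $K$, and we do not treat $K=0$.

### 1.2. Main difficulties

The scheme comes from the work of Maulén and Muñoz [22] on the good Boussinesq system, which builds on [20, 18]. A first virial estimate reduces the problem to a localized quantity. That quantity is then controlled through a regularized transformed variable, which does not see the modulation at leading order. Orthogonality to $JQ_c$ makes $c'$ quadratic. Three obstacles are absent from [22].

*No orbital stability to start from.* The Hessian of the action is strongly indefinite. We therefore extract orbital stability from the virial estimates themselves, using only that the wave outruns sound. Mizumachi [23] used this mechanism for lattices. Closing a virial estimate with a linear estimate for a truncated unknown is the approach of [7, 2].

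*Shocks.* The solution cannot be differentiated. Our first virial functional is a weighted relative entropy, in the sense of Dafermos and DiPerna [8, 11]. Its weight is steep across the wave, as in Goodman's method [14], so that only compact terms remain. These can be estimated in $H^{-2}$.

*Fast compressions.* A compression of small energy and large amplitude can overtake the wave, and then the virial inequality fails. We exclude this by a maximum principle for a Riemann invariant *plus a large multiple of the energy lying ahead of it*. The proof uses Lax's exponential entropies [19], which are explicit for isothermal flow [16].

### 1.3. Organization of this work

Section 2 contains the linear setting, the modulation and the density bound. The first virial estimate is in Section 3, and the transformed system is in Section 4. Section 5 links the two. Section 6 verifies (S), using a virial identity for the dual variable, and Section 7 concludes.

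## 2. Spectral analysis, modulation and density bound

### 2.1. Rewriting of the problem

Let $\mathcal D_c(\psi,F)=(\psi'+v_cF,\ F'+v_c\rho_c\psi)$. Eliminating $F$ gives a positive Sturm–Liouville operator, so $\mathcal D_c^{-1}$ has an exponentially decaying kernel.

Fix $\kappa\in(0,1)$ such that this kernel, the profiles with their derivatives, and the $c$-derivatives of all of these are $O(e^{-4\kappa|\cdot|})$ for $c$ near $c_0$. Put $k(y)=e^{-\kappa|y|}$.

Given $V$, let $(\psi,F)=-\mathcal D_c^{-1}(E_cV,\rho_cV)$ and $\mathcal G_cV=E_cF-\rho_c\psi$. Then $(\mathcal G_cV)'=F$. The operator $\mathcal G_c$ is symmetric, because
$$\langle\mathcal G_cV_1,V_2\rangle=\int\big(\psi_1F_2'+\psi_2F_1'+v_c\rho_c\psi_1\psi_2-v_cF_1F_2\big).$$
The linearization of (1.2) in the moving frame is $w_t=\mathcal L_cw$, where
$$\mathcal L_c=\partial_yJ\mathbf L_c,\qquad J=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad \mathbf L_c=\begin{pmatrix}Kv_c^{-2}+\mathcal G_c&c\\c&1\end{pmatrix}.$$
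We have $\mathbf L_cQ_c'=0$, $\mathcal L_c\partial_cQ_c=-Q_c'$ and $\mathcal L_c^*JQ_c=0$.

Let $H^s_\beta$ have norm $\|e^{\beta y}f\|_{H^s}$, and write $L^2_\beta=H^0_\beta$. The decay rate of $Q_c$ is $\kappa_c=(1-(c^2-K)^{-1})^{1/2}$.

**(S)** *For some $\beta_0\in(0,\kappa_{c_0})$, the operator $\mathcal L=\mathcal L_{c_0}$ on $L^2_{\beta_0}$ has no nonzero eigenvalue with $\operatorname{Re}\lambda\ge0$, and its generalized kernel has dimension two.*

We assume (S) until Section 6. The next lemma is proved in Section 3.3, by a purely linear argument.

**Lemma 2.1.** *For every small $\beta>0$, zero is an isolated eigenvalue of $\mathcal L$ on $L^2_\beta$. Its spectral projection $P$ has range $\operatorname{span}\{Q_{c_0}',\partial_cQ_{c_0}\}$, and*
$$\|e^{t\mathcal L}(1-P)\|\le Ce^{-t/C}.$$
*Moreover, $(1-\mathcal L)^2:L^2_\beta\to H^{-2}_\beta$ is an isomorphism, and $\langle\partial_cQ_{c_0},JQ_{c_0}\rangle\ne0$.*

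### 2.2. Modulation

Write $y=x-X(t)$, and let a bar denote a profile of speed $c(t)$ evaluated at $y$. Set
$$w=(V,U)=(v-\bar v,u-\bar u),\qquad \psi=\phi-\bar\phi,\qquad F=E-\bar E,$$
$$\eta=\frac{U^2}2+K\Big(\frac V{\bar v}-\log\frac v{\bar v}\Big),\qquad q=(p(v)-p(\bar v))U.$$
We always have $|w|\lesssim\eta^{1/2}+\eta$. When $v$ is bounded below, $\eta\simeq U^2+\min(V^2,|V|)$.

Apply the implicit function theorem in $L^1+L^2$, using Lemma 2.1. As long as $w$ and $c-c_0$ are small, it gives parameters $c,X$ such that
$$\langle w,Q_c'\rangle=\langle w,JQ_c\rangle=0.\tag{2.1}$$
They are $C^1$ because $(v-1,u)\in C^1_tH^{-1}$. Initially, $|c-c_0|+\|w\|_{L^2\cap L^\infty}\lesssim\delta$.

Put $\varepsilon=\delta^{1/2}$ and $\mu=|X'-c|+|c'|$. We work on a bounded interval $[0,T]$ on which
$$\int\eta+|c-c_0|^2\le\varepsilon^2.\tag{2.2}$$
Unless stated otherwise, constants do not depend on $T$, $\delta$ or the solution.

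Appendix A shows that $\phi$ and $E$ are Lipschitz in $(t,x)$, and that
$$g=\phi_t+uE,\quad j=E_t+u\rho\qquad\text{solve}\qquad g_x+vj=u,\quad j_x+v\rho g=0\quad\text{in }H^1.\tag{2.3}$$
Let $\bar g,\bar j$ be the corresponding profiles of the exact wave. Define
$$a=g-\bar g,\qquad b=j-\bar j,\qquad s=|(\psi,F,a,b)|.$$
Subtracting the equations of the wave gives
$$\begin{aligned}\mathcal D_c(\psi,F)&=-\big(V\bar E+VF,\ \ V\rho+\bar v\bar\rho(e^\psi-1-\psi)\big),\\ \mathcal D_c(a,b)&=\big(U-V\bar j-Vb,\ \ -(v\rho-\bar v\bar\rho)(\bar g+a)\big).\end{aligned}\tag{2.4}$$
Let $\mathcal T_cw$ be the solution $(\psi,F,a,b)$ of the linear part of (2.4).

**Lemma 2.2.** *One has*
$$s^2\lesssim(k*|w|)^2\lesssim k*\eta\le\varepsilon^2,\qquad |(\psi,F,a,b)-\mathcal T_cw|\lesssim k*\eta.$$

*Proof.* Let $H=k*|w|$. Cauchy–Schwarz gives $H^2\lesssim k*\eta+(k*\eta)^2\lesssim k*\eta$. Since $H(y')\le e^{\kappa|y-y'|}H(y)$, we have
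$$k^4*\big((|V|+H)H\big)\lesssim\varepsilon H.$$
So the two systems in (2.4) can be solved in turn by contraction, in the norm $\sup|\cdot|/H$. The solutions lie in $H^1$, and by uniqueness they are ours. Finally, the nonlinear terms in (2.4) are $O((|V|+s)s)=O(\eta+k*\eta)$, which gives the second bound. ∎

**Lemma 2.3.** *On any time interval where $v\ge v_*>0$, the following hold with constants depending on $v_*$:*
$$w_t=\mathcal L_cw+(X'-c)(Q_c+w)_y-c'\partial_cQ_c+\partial_y(0,\mathcal N),\qquad|\mathcal N|\lesssim\eta+k*\eta,\tag{2.5}$$
$$|c'|\lesssim\int k\eta,\qquad \mu\lesssim|\langle w,\mathcal L_c^*Q_c'\rangle|+\int k\eta\lesssim\Big(\int k\eta\Big)^{1/2},\tag{2.6}$$
$$\eta_t+q_x\le UF+Ck(y)(\eta+\mu^2).\tag{2.7}$$
*Here (2.5) is written in the variables $(t,y)$, and (2.7) in the variables $(t,x)$.*

*Proof.* We have
$$p(v)-p(\bar v)=-\frac{KV}{\bar v^2}+\frac{KV^2}{v\bar v^2},$$
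and the last term is $O(\eta)$. By Lemma 2.2, the perturbation of $\rho-\frac12E^2$ is $-\mathcal G_cV+O(k*\eta)$. This gives (2.5).

Differentiating (2.1) gives a linear system for $(X'-c,c')$. Its matrix is diagonal and invertible up to an error $O((\int k\eta)^{1/2})$. Since $\mathcal L_c^*JQ_c=0$, we obtain (2.6). Inequality (2.7) is proved in Appendix A. ∎

### 2.3. Density bound

**Proposition 2.4.** *For every $\theta>0$, if $\delta$ is small enough, then $v\ge(1-\theta)\bar v$ on $[0,T]$.*

Let $R^\pm=\pm u-\sqrt K\log v$. The proof rests on a comparison principle.

**Lemma 2.5.** *Fix a sign and $l\in\mathbb R$. Let $\Gamma$ be bounded and continuous on $[t_0,t_1]\times\mathbb R$ and Lipschitz in $x$, with $\Gamma_t\le\Gamma_0\in L^\infty$ in distributions. Suppose that $R^\pm+\Gamma\le l$ at time $t_0$, and that*
$$\pm E+\Gamma_0\pm\frac{\sqrt K}v\Gamma_x\le-1\quad\text{a.e. on }\{R^\pm+\Gamma\ge l\}.\tag{2.8}$$
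*Then $R^\pm+\Gamma\le l$ on $[t_0,t_1]$.*

*Proof.* In this proof constants may depend on the solution. For $\ell\gg1$, let $\sigma>0$ solve $\sigma(\sigma+1/\ell)=K$, so that $\sigma=\sqrt K+O(1/\ell)$. Then
$$h=\exp\big(\ell(\pm u-\sigma\log v)\big)$$
is a convex entropy with flux $\pm\sigma h/v$, and $h\simeq e^{\ell R^\pm}$ uniformly in $\ell$.

Test its entropy inequality with $e^{\ell\Gamma-|x|}$. To do so, mollify $\Gamma$ and pass to the limit by dominated convergence. For $I=\int he^{\ell\Gamma-|x|}dx$ we get
$$I'\le CI+\ell\int he^{\ell\Gamma-|x|}\Big(\pm E+\Gamma_0\pm\frac\sigma v\Gamma_x\Big)\le CI+C\ell e^{\ell l},$$
where the last step uses (2.8). Hence $I\le C\ell e^{\ell l}$. Take $\ell$-th roots and let $\ell\to\infty$. ∎

*Proof of Proposition 2.4.* We show that $R^\pm-\bar R^\pm\le2\theta$, for any given $\theta<\frac12$. Adding the two bounds gives the claim, after renaming $\theta$.

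*Step 1: a rough bound.* By Lemma 2.2, $\|E\|_\infty\le C$. Apply Lemma 2.5 with $\Gamma=-(1+C)(t-t_0)$. It shows that if $R^\pm-\bar R^\pm\le1$ at time $t_0$, then $v\ge v_*$ on $[t_0,t_0+1]\cap[0,T]$, with $v_*=v_*(K,c_0)$. By induction over unit time intervals, we may therefore assume $v\ge v_*$ and use Lemma 2.3.

*Step 2: the energy flux through a characteristic.* Put $r=\bar v/v$ and $z=\pm U/\sqrt K$. Then $R^\pm-\bar R^\pm=\sqrt K(z+\log r)$, and
$$\pm q-\frac{\sqrt K}v\eta=\frac{K^{3/2}}{\bar v}f(r,z),\qquad f=(r-1)z-\frac{rz^2}2-(1-r+r\log r).$$
We claim that, for some $\gamma_\theta>0$,
$$\pm q-\frac{\sqrt K}v\eta\le-\gamma_\theta(1+r)\quad\text{whenever }R^\pm-\bar R^\pm\ge\theta.\tag{2.9}$$

If $r\le1$, then $z\ge\theta/\sqrt K$. All three terms of $f$ are nonpositive, and their sum is bounded away from zero.

If $r\ge1$, write
$$f=-\frac r2\Big(z-1+\frac1r\Big)^2-f_0(r),\qquad f_0(1)=0,\qquad f_0'(r)=\log r-\frac{1-r^{-2}}2.$$
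Here $f_0>0$ for $r>1$, and $f_0(r)/r\to\infty$. For $r$ near $1$, the square is bounded below. This proves (2.9).

*Step 3: comparison.* Let $e_+=\int_x^\infty\eta$ and $e_-=\int_{-\infty}^x\eta$. By (2.2), (2.6) and (2.7),
$$0\le e_\pm\le\varepsilon^2,\qquad\partial_xe_\pm=\mp\eta,\qquad\partial_te_\pm\le\pm q+C\varepsilon^2.$$
Take $\Gamma=-\bar R^\pm+Ae_\pm$ and $l=2\theta$, where $A\varepsilon^2\le\theta$. The initial condition of Lemma 2.5 holds for small $\delta$.

On $\{R^\pm+\Gamma\ge l\}$ we can use (2.9). There the left side of (2.8) is at most
$$(C_1-A\gamma_\theta)(1+r)+CA\varepsilon^2.$$
Choose $A=(C_1+2)/\gamma_\theta$, and then $\delta$ small. Lemma 2.5 concludes the proof. ∎

## 3. First virial estimates

### 3.1. Notation and statement

Define
$$\Theta=\bar\rho(\psi e^\psi-e^\psi+1)+\tfrac12F^2,\qquad\mathcal E=\eta+v\Theta,\qquad\mathcal F=q+\psi b-U\Theta.$$
Then $\eta\le\mathcal E\lesssim\eta+s^2$. For constants $\nu,M>0$ and a function $B(t)$, set
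$$\vartheta(y)=\frac1{1+e^{-\nu y}},\qquad m(y)=\exp\Big(M\int_{-\infty}^yk\Big),\qquad\mathcal I=\int\vartheta(y-B)\,m(y)\,\mathcal E\,dy.$$
The localized quantity that remains to be controlled is
$$Z^2=\mu^2+\int k^{1/2}s^2 .$$

**Proposition 3.1.** *There are $\nu\in(0,\kappa/4]$ and $M,\gamma_1,C>0$ such that, for small $\delta$ and every $C^1$ function $B$ with $-\gamma_1\le B'\le0$,*
$$\frac{d\mathcal I}{dt}+\frac1C\int e^{-\nu|y-B|}\eta\le C\min(1,e^{-\nu B})Z^2.\tag{3.1}$$

We need two identities, proved in Appendix A.

**Lemma 3.2.** *In the variables $(t,x)$,*
$$(v\Theta)_t+(\psi b-U\Theta)_x=-UF+O\big(k(|w|+s+\mu)s\big),\tag{3.2}$$
$$(ab)_x=bU-vb^2-v\rho a^2+O\big(k(|w|+s)s\big).\tag{3.3}$$

### 3.2. Proof of Proposition 3.1

*Step 1: the wave is supersonic.* We claim that there is $\gamma>0$ such that, pointwise,
$$\mathcal F-X'\mathcal E+\frac1c(ab)_x\le-\gamma(\eta+s^2)+Cks^2.\tag{3.4}$$

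Write $\eta=\frac12(U^2+\tilde V^2)$ with $\tilde V\ge0$. Then $\frac12\tilde V^2=\int_{\bar v}^v(p(\bar v)-p)$. Together with Proposition 2.4, this gives
$$|q|\le\frac{\sqrt K}{\min(v,\bar v)}|U|\tilde V\le\frac{\sqrt K}{(1-\theta)\bar v}|U|\tilde V.$$
The terms $U\Theta$ and $(X'-c)\mathcal E$ are $O(\varepsilon(\eta+s^2))$. The remainder in (3.3) is at most $\theta\eta+C_\theta ks^2$ for small $\delta$.

Suppose first that $|y|\ge y_0(\theta)$, with $y_0$ large. Then $v\ge1-2\theta$, and the terms carrying a factor $v$ are nonpositive. Up to $C\theta(\eta+s^2)+C_\theta ks^2$, the left side of (3.4) is at most
$$\begin{aligned}&\sqrt K|U|\tilde V-\frac c2(U^2+\tilde V^2+\psi^2+F^2)+\psi b+\frac1c(bU-b^2-a^2)\\&=-\frac1{2c}\Big[(c^2-K-1)U^2+(c\tilde V-\sqrt K|U|)^2+(c\psi-b)^2+(U-b)^2+c^2F^2+2a^2\Big].\end{aligned}$$
This form is negative definite, because $c^2>1+K$.

Now let $|y|\le y_0$. By (1.3), $q-c\eta\le-3\gamma\eta$ for small $\gamma$ and $\theta$. Every other term is nonpositive or is bounded by $\theta\eta+C_\theta ks^2$. Fixing $\theta$ small proves (3.4).

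*Step 2: the weight.* Adding (2.7) and (3.2) gives
$$\mathcal E_t+\mathcal F_x\le C_2k(\eta+s^2+\mu^2).$$
The weight $W=\vartheta(y-B)m$ satisfies
$$W_y=\vartheta'm+MkW,\qquad|W_{yy}|\le\nu W_y+C_MkW,\qquad W_t\le\gamma_1W_y.$$
Multiply by $W$, use (3.4), and integrate the term $(ab)_x$ by parts:
$$\mathcal I'\le-(\gamma-\nu-C\gamma_1)\int W_y(\eta+s^2)+C_2\int kW\eta+C_M\int kW(s^2+\mu^2).$$
Choose $\nu$ and $\gamma_1$ so small that $\nu+C\gamma_1\le\gamma/2$, and take $M=4C_2/\gamma$. The middle term is then absorbed. Since $W_y\gtrsim e^{-\nu|y-B|}$ and $W\lesssim\min(1,e^{\nu(y-B)})$, we obtain (3.1). ∎

Define
$$\mathcal Z=\int_0^TZ^2dt,\qquad N(B)=\int_0^T\!\!\int e^{-\nu|y-B|}\eta,\qquad N_*=\sup_BN(B).$$
Integrate (3.1) with $B$ constant, and also let $B\to-\infty$. This gives
$$N(B)\lesssim\delta^2+e^{-\nu B}\mathcal Z,\qquad N_*+\sup_{[0,T]}\int\eta\lesssim\delta^2+\mathcal Z.\tag{3.5}$$

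### 3.3. Proof of Lemma 2.1

The operator $\mathcal L$ is a symmetrizable hyperbolic operator plus a bounded one. Its principal matrix is invertible by (1.3). So it generates a semigroup on $L^2_\beta$, with domain $H^1_\beta$.

*Quasi-compactness.* For the linear flow, take $(\psi,F,a,b)=\mathcal T_{c_0}w$ and
$$\mathcal E=\tfrac12\big(U^2+K\bar v^{-2}V^2+\bar v\bar\rho\psi^2+\bar vF^2\big),\qquad\mathcal F=-K\bar v^{-2}VU+\psi b.$$
The quadratic parts of the computations in Appendix A and Step 1 give $\mathcal E_t+\mathcal F_x\lesssim k(|w|^2+s^2)$, together with (3.4) for $X'=c_0$. No smallness or modulation is involved.

Step 2 with the weight $e^{2\beta y}m(y)$, for small $\beta$, then yields
$$\|e^{t\mathcal L}w\|_{L^2_\beta}^2\le Ce^{-t/C}\|w\|_{L^2_\beta}^2+C\int_0^t\|k^{1/4}\mathcal T_{c_0}e^{\tau\mathcal L}w\|_{L^2}^2d\tau.$$
Since $\mathcal T_{c_0}$ maps $L^2_\beta$ to $H^1_\beta$, the operator $k^{1/4}\mathcal T_{c_0}:L^2_\beta\to L^2$ is compact. The last integral therefore tends to zero along weakly null sequences. Hence the essential norm of $e^{t\mathcal L}$ is less than one for large $t$.

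By [12, Theorem V.3.7], the spectrum in $\operatorname{Re}\lambda\ge0$ consists of finitely many eigenvalues of finite algebraic multiplicity. The semigroup decays exponentially on the complementary spectral subspace.

*Change of weight.* The eigenvalue problem is a first-order ODE system for $(V,U,\psi,F)$. Its exponents $\zeta$ at infinity solve
$$(\lambda-c\zeta)^2=K\zeta^2+\frac{\zeta^2}{1-\zeta^2}.$$
For $|\operatorname{Re}\zeta|<1$, the last term equals $\int_{\mathbb R}\sinh^2(\zeta x/2)e^{-|x|}dx$. The function $z\mapsto(\operatorname{Re}\sqrt z)^2=\frac12(|z|+\operatorname{Re}z)$ is subadditive. So if $\operatorname{Re}\zeta=-\alpha\in(-\kappa_c,0)$, then
$$\operatorname{Re}\lambda\le-\alpha\Big(c-\sqrt{K+(1-\alpha^2)^{-1}}\Big)<0.$$
Thus for $\operatorname{Re}\lambda\ge0$ there is no exponent in the strip $-\kappa_c<\operatorname{Re}\zeta<0$.

Use the resulting exponential dichotomy on $y>0$, and induct along Jordan chains. Every generalized eigenfunction in $L^2_\beta$ with $\operatorname{Re}\lambda\ge0$ and $\beta<\beta_0$ then lies in $L^2_{\beta_0}$. Now (S) gives the decay estimate.

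*Remaining claims.* The number $1$ is in the resolvent set of $\mathcal L$ and of $\mathcal L^*$. Elliptic regularity for $\mathcal L^*$ and duality give the stated isomorphism.

Finally, $\langle\cdot,JQ_{c_0}\rangle$ is a nonzero functional conserved by the flow. It vanishes on the decaying subspace and on $Q_{c_0}'$. So it cannot vanish on $\partial_cQ_{c_0}$. ∎

## 4. Transformed system

Fix $\beta\le\nu/4$ as in Lemma 2.1, and write $\|\cdot\|_{-2}$ for the norm of $H^{-2}_\beta$. For $B\ge1$, let $\chi(y)=\chi_0(y-B)$, where $\chi_0$ is a smooth cutoff equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. The transformed variable is
$$z=(1-P)(1-\mathcal L)^{-2}(\chi w).$$

**Proposition 4.1.** *With a constant independent of $B$,*
$$\int_0^T\|\chi w\|_{-2}^2dt\lesssim e^{2\beta B}\delta^2+\big(e^{-\nu B/2}+\varepsilon^2e^{2\beta B}\big)\mathcal Z.\tag{4.1}$$

*Proof.* By (2.5),
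$$z_t=\mathcal Lz+(1-P)(1-\mathcal L)^{-2}(f_1+f_2+f_3),$$
where
$$f_1=-\chi'J\mathbf L_{c_0}w+\partial_y(0,[\chi,\mathcal G_{c_0}]V),\qquad f_2=\chi\partial_y\mathbf N,\qquad f_3=\chi\big((X'-c)Q_c'-c'\partial_cQ_c\big),$$
and $\mathbf N=(0,\mathcal N)+(X'-c)w+J(\mathbf L_c-\mathbf L_{c_0})w$. We use the embedding $L^1+L^2\subset H^{-1}$ throughout.

*Control of $f_1$.* If $\chi(y)\ne\chi(y')$, then $|y-y'|\ge|y-B|+|y'-B|-2$. Hence
$$|[\chi,\mathcal G_{c_0}]V(y)|\lesssim k(y-B)\,(k*|w|)(B).$$
It follows that $\|f_1\|_{-2}\lesssim e^{\beta B}(k*|w|)(B)$. By Lemma 2.2,
$$\int_0^T\|f_1\|_{-2}^2\lesssim e^{2\beta B}N(B).$$

*Control of $f_2$.* We have $|\mathbf N|\lesssim\eta+\varepsilon(\eta+k*\eta)^{1/2}$. Estimate the first term in $L^1$, using Cauchy–Schwarz and (2.2), and the second in $L^2$:
$$\int_0^T\|f_2\|_{-2}^2\lesssim\varepsilon^2\int_0^T\!\!\int_{y<B+1}e^{2\beta y}(\eta+k*\eta)\lesssim\varepsilon^2e^{2\beta B}N_*.$$

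*Control of $f_3$.* The projection $1-P$ annihilates $Q_{c_0}'$ and $\partial_cQ_{c_0}$. Therefore
$$\|(1-P)f_3\|_{L^2_\beta}\lesssim(e^{-\kappa B}+\varepsilon)\mu.$$

Duhamel's formula, Lemma 2.1 and Young's inequality now give
$$\int_0^T\|z\|_{L^2_\beta}^2\lesssim e^{2\beta B}\big(\delta^2+N(B)+\varepsilon^2N_*\big)+(e^{-2\kappa B}+\varepsilon^2)\mathcal Z.$$

It remains to recover $P(\chi w)$. By Lemma 2.1, it is determined by its pairings with $Q'_{c_0}$ and $JQ_{c_0}$. By (2.1), the pairings of $\chi w$ with these two functions are $O\big((e^{-\kappa B}+\varepsilon)(\int k\eta)^{1/2}\big)$. Hence
$$\|\chi w\|_{-2}^2\lesssim\|z\|_{L^2_\beta}^2+(e^{-2\kappa B}+\varepsilon^2)\int k\eta.$$
Insert (3.5) and use $2\beta-\nu\le-\nu/2$ to obtain (4.1). ∎

## 5. Coercivity estimate

**Lemma 5.1.** *For every $\theta>0$ there are $C_\theta,B_\theta$ such that, for $B\ge B_\theta$,*
$$Z^2\le(\theta+C_\theta\varepsilon^2)\int e^{-\nu|y|}\eta+C_\theta\|\chi w\|_{-2}^2.$$

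*Proof.* Split $w=w_1+w_2$ with $w_2=(V\mathbf 1_{V>1},0)$. Then $|w_1|^2+|w_2|\lesssim\eta$. By Lemma 2.2 and (2.6),
$$Z^2\lesssim\|\mathcal Kw_1\|^2+\varepsilon^2\int e^{-\nu|y|}\eta,\qquad\mathcal Kf=\big(k^{1/4}\mathcal T_{c_0}f,\ \langle f,\mathcal L^*Q_{c_0}'\rangle\big).$$

The operator $\mathcal K$ is compact from $L^2(e^{-\nu|y|}dy)$ to $L^2\times\mathbb R$. By finite-rank approximation, for each $\theta'>0$ there are finitely many $g_i\in C_c^\infty$ such that
$$\|\mathcal Kf\|^2\le\theta'\int e^{-\nu|y|}|f|^2+\sum_i\langle f,g_i\rangle^2.$$
If $B$ lies to the right of their supports, then
$$|\langle w_1,g_i\rangle|\le|\langle\chi w,g_i\rangle|+C\int|g_i|\eta\le C_{\theta'}\|\chi w\|_{-2}+C_{\theta'}\varepsilon\Big(\int e^{-\nu|y|}\eta\Big)^{1/2}.$$
Take $\theta'$ to be a small multiple of $\theta$. ∎

## 6. Dual virial estimate and the spectral condition

**Proposition 6.1.** *Condition (S) holds in cases (a) and (b) of Theorem 1.1.*

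### 6.1. Small waves

Let $c=\sqrt{1+K}+\epsilon$ and $\beta_0=b_0\epsilon^{1/2}$, with $b_0>0$ small and fixed. Then $\beta_0<\kappa_c$ for small $\epsilon$.

Bae and Kwon [4] prove the following for small $\epsilon$. The linearization of (1.1) on $L^2_{\beta_0}\times L^2_{\beta_0}$ has no eigenvalue in $\operatorname{Re}\lambda\ge0$ other than $0$, which has algebraic multiplicity two.

Let $\xi=-\int_y^\infty V$ be the displacement. The linearized change to Eulerian variables is
$$(V,U)\mapsto\big(-v_c^{-1}(\xi/v_c)',\ U-u_c'\xi/v_c\big),$$
read at the point $\int_0^yv_c=y+O(1)$. This map is bounded and injective on $L^2_{\beta_0}$, and it intertwines the two linearizations. Hence (S) holds.

### 6.2. The limit problem at large temperature

Let $G=(1-\partial_y^2)^{-1}$, with kernel $G(y)=\frac12e^{-|y|}$. For $1<\omega<\frac43$, let $\Phi$ be the even solitary wave solving
$$\omega\Phi-\tfrac12\Phi^2=G\Phi.\tag{6.1}$$
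This is the Fornberg–Whitham wave, whose orbital stability is studied in [10]. Put
$$\alpha=\tfrac43-\omega,\qquad d=\omega-\Phi,\qquad \varphi=-\Phi'/\Phi,\qquad L=d-G.$$
Then $L\Phi'=0$ and $L\partial_\omega\Phi=-\Phi$. Applying $1-\partial_y^2$ to (6.1) gives an ODE with first integral
$$4d^2\varphi^2=d^2-\alpha(2d+\omega)=(d-\alpha)^2-\tfrac43\alpha.\tag{6.2}$$
Thus $d$ increases with $|y|$, from $\alpha+\sqrt{4\alpha/3}$ to $\omega$. By (6.2), $\varphi^2$ increases with $d$. So $\varphi$ is bounded and strictly increasing.

**Lemma 6.2.** *Let $1<\omega\le1.3333$ and $0<\beta<(1-1/\omega)^{1/2}$. Then $\partial_yL-\Lambda:H^1_\beta\to L^2_\beta$ is invertible for $\operatorname{Re}\Lambda\ge0$, $\Lambda\ne0$. Zero is an isolated eigenvalue of algebraic multiplicity two.*

*Proof. Step 1: the slope.* Let
$$\mathsf S=2\sqrt{\omega(\omega-1)},\qquad \mathsf A=\operatorname{arccosh}\frac{\omega-\alpha}{\sqrt{4\alpha/3}}.$$
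From (6.2), $\int\Phi=4(\mathsf S+\alpha\mathsf A)$. From (6.1), $\int\Phi^2=2(\omega-1)\int\Phi$. Since $\partial_\omega(\mathsf S+\alpha\mathsf A)=3\omega/\mathsf S-\mathsf A$, we get
$$\frac18\frac d{d\omega}\int\Phi^2=\frac74\mathsf S-\Big(2\omega-\frac73\Big)\mathsf A.$$
Now $2\omega-\frac73\le\omega-1\le\mathsf S/4$. Also $\alpha\ge1/30000$ gives $e^{\mathsf A}\le400$, so $\mathsf A<7$. Hence $\langle\partial_\omega\Phi,\Phi\rangle>0$.

By the Birman–Schwinger principle, $L$ has the same index and nullity as $-\partial_y^2+1-1/d$. The kernel of the latter is spanned by $d\Phi'$, which has one zero. So $L$ has one negative eigenvalue and kernel $\mathbb C\Phi'$. Since $\langle L\partial_\omega\Phi,\partial_\omega\Phi\rangle<0$, it follows that
$$\langle LV,V\rangle\ge0\ \text{ for }V\perp\Phi,\quad\text{with equality only on }\mathbb C\Phi'.\tag{6.3}$$

*Step 2: decay of eigenfunctions.* The equation $(LV)'=\Lambda V$ is a third-order ODE for $g=GV$. Its exponents at both infinities solve
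$$\Lambda=\omega\zeta-\frac{\zeta}{1-\zeta^2}.$$
Use the formula $\zeta/(1-\zeta^2)=\int_0^\infty\sinh(\zeta x)e^{-x}dx$. It shows that for $\operatorname{Re}\Lambda\ge0$ no exponent has $-(1-1/\omega)^{1/2}<\operatorname{Re}\zeta<0$. Therefore $\partial_yL-\Lambda$ is Fredholm of index zero.

Let $V$ be an eigenfunction with $\Lambda\neq0$, and introduce the dual variable $z=LV$. If $\operatorname{Re}\Lambda>0$, no exponent is imaginary, so $V$ decays exponentially at both ends.

If $\Lambda=i\tau$, there is exactly one imaginary exponent $i\xi$. It is simple, and $\tau\xi>0$. So $V=A_0e^{i\xi y}$ at $-\infty$, up to exponentially small terms. From $z'=i\tau V$ and $V=g-g''$, the quantity
$$|z|^2+2\tau\operatorname{Im}(g'\bar g)$$
is constant. (In this section a bar denotes complex conjugation.) It vanishes at $+\infty$, and at $-\infty$ it is a positive multiple of $|A_0|^2$. Thus $A_0=0$, and again $V$ decays exponentially.

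*Step 3: the case $\operatorname{Re}\Lambda>0$.* Pairing the equation with $z$ and with $\Phi$ gives $\langle LV,V\rangle=0$ and $V\perp\Phi$. By (6.3), $LV=0$. Then $\Lambda V=0$, a contradiction.

*Step 4: the case $\Lambda=i\tau\ne0$.* The dual variable solves $Lz'=i\tau z$, so $\operatorname{Re}\int\varphi\bar zLz'=0$. The weight $\varphi$ is the one Martel used for gKdV [20]. Put $f=z/\Phi$ and
$$\mathsf J(y,y')=-G'(y-y')\big(\varphi(y)-\varphi(y')\big)\Phi(y)\Phi(y').$$
This kernel is symmetric, and it is positive for $y\ne y'$. Since $G\Phi'=d\Phi'$,
$$\int\mathsf J\,dy'=\Phi'\,G\Phi'-\Phi\,(G\Phi')'=\Phi^2(d\varphi)'.$$
Therefore
$$\operatorname{Re}\int\varphi\bar zLz'=-\frac12\int(d\varphi)'|z|^2+\frac12\iint\mathsf J\operatorname{Re}\big(\bar f(y)f(y')\big)=-\frac14\iint\mathsf J\,|f(y)-f(y')|^2.$$
So $z$ is a multiple of $\Phi$, and $i\tau z=Lz'=0$. Then $V=z'/(i\tau)=0$, a contradiction.

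*Step 5: the case $\Lambda=0$.* If $(LV)'=0$ in $L^2_\beta$, then $LV=0$, and the ODE gives $V\in\mathbb C\Phi'$. Next, $(L\partial_\omega\Phi)'=-\Phi'$. Finally, pairing $(LV)'=\partial_\omega\Phi$ with $\Phi$ would contradict Step 1. So the multiplicity is two. ∎

### 6.3. End of the proof of Proposition 6.1

By compactness, it suffices to consider $K\to\infty$ with $c^2-K\to\omega\in(1,1.3333]$. Fix $\beta$ as in Lemma 6.2.

*Convergence.* Put $\Phi_K=2K(1-v_c)$ and $D_K=-2KE_c$. By (1.2) and (1.3), they solve a reversible planar system. Along the orbit of $\Phi$, this system converges smoothly to
$$(\omega-\Phi)\Phi'=D,\qquad D'=(\omega-1)\Phi-\tfrac12\Phi^2.$$
The unstable manifold of the origin meets $\{D=0\}$ transversally. So the wave exists for large $K$, and $\Phi_K\to\Phi$ with all derivatives and with uniform exponential decay.

Set $\mathfrak a=K/v_c^2$ and $L_K=c^2-\mathfrak a-\mathcal G_c$. For large $K$:

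- $c^2-\mathfrak a\ge d_0>0$, $\mathfrak a\ge c^2/2$ and $\|\mathfrak a'\|_{L^1}\le C$;
- $\mathcal G_c\to G$ in norm, from $L^2_\beta$ to $H^1_\beta$;
- $\partial_yL_K\to\partial_yL$ in norm, from $H^1_\beta$ to $L^2_\beta$.

Since $\partial_y:H^1_\beta\to L^2_\beta$ is invertible, we can eliminate $U$ from $\mathcal L_c-\lambda$ without changing multiplicities. What remains is the pencil
$$\partial_yL_K-\Lambda+\frac{\Lambda^2}{4c^2}\partial_y^{-1},\qquad\Lambda=2c\lambda.\tag{6.4}$$

*A bound on $\Lambda$.* Let $(V,U)$ be an eigenfunction with $\operatorname{Re}\lambda\ge0$. Take
$$W=\exp\Big(2\beta y+\frac4{d_0}\int_{-\infty}^y|\mathfrak a'|\Big)$$
and pair the equation with $W(\mathfrak aV,U)$:
$$\int W'\big(c\mathfrak a|V|^2+c|U|^2+2\mathfrak a\operatorname{Re}V\bar U\big)\le c\int W|\mathfrak a'||V|^2+2\int W|U||(\mathcal G_cV)'|.$$
The bracket on the left is at least $\frac{d_0}{2c}(\mathfrak a|V|^2+|U|^2)$. So the first term on the right is absorbed, and Young's inequality gives
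$$\|V\|_{L^2_\beta}\lesssim\|(\mathcal G_cV)'\|_{L^2_\beta}\lesssim\|V\|_{H^{-1}_\beta}+o(1)\|V\|_{L^2_\beta}.$$
By interpolation, $\|V\|_{L^2_\beta}\lesssim\|\partial_y^{-2}V\|_{L^2_\beta}$, uniformly in $K$.

On the other hand, (6.4) reads $L_KV=\lambda(2c\partial_y-\lambda)\partial_y^{-2}V$. On $L^2_\beta$, the symbol of $2c\partial_y-\lambda$ has modulus at least $2c\beta$. Hence $|\Lambda|\,\|\partial_y^{-2}V\|_{L^2_\beta}\lesssim\|V\|_{L^2_\beta}$, and so $|\Lambda|\le C$.

*Conclusion.* For bounded $\Lambda$, the pencil (6.4) converges in norm to $\partial_yL-\Lambda$. By Lemma 6.2, it is invertible for $\operatorname{Re}\Lambda\ge0$, $|\Lambda|\le C$, outside a small disc around $0$. By the operator Rouché theorem [13], its total multiplicity in that disc is two. The chain $Q_c',\partial_cQ_c$ accounts for both. This proves (S). ∎

## 7. Proof of the Main Theorem

### 7.1. Adding the estimates

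Integrate Lemma 5.1 in time, and use (3.5) and (4.1):
$$\mathcal Z\le C_{\theta,B}\,\delta^2+\Big(C\theta+C_\theta e^{-\nu B/2}+C_{\theta,B}\,\varepsilon^2\Big)\mathcal Z.$$
Choose $\theta$ small, then $B$ large, and then $\delta_0$ small. Since $T$ is finite, so is $\mathcal Z$, and we obtain $\mathcal Z\lesssim\delta^2$. By (3.5) and (2.6),
$$\sup_{[0,T]}\int\eta+\int_0^T\big(Z^2+|c'|\big)dt\lesssim\delta^2.\tag{7.1}$$
The left side of (2.2) is continuous in time, and we have bounded it by $C\delta^2\le\frac12\varepsilon^2$. So the modulation and (7.1) extend to $[0,\infty)$.

In particular, $c(t)$ converges to some $c_+$ with $|c_+-c_0|\lesssim\delta$. This proves (1.4).

### 7.2. End of proof

Fix $Y>0$ and apply Proposition 3.1 with $B(t)=-Y+\gamma_1(T-t)$:
$$\int_{y>-Y}\eta(T)\lesssim\int\vartheta(y+Y-\gamma_1T)\,\mathcal E(0)\,dy+\int_0^Te^{\nu Y-\nu\gamma_1(T-t)}Z(t)^2dt.$$
Both terms tend to zero as $T\to\infty$, by dominated convergence. Since $c(t)\to c_+$, this gives (1.5).

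Together with (7.1), it also gives $\int k\eta\to0$. Then $X'(t)\to c_+$ by (2.6). ∎

## Appendix A. Proof of the virial identities

**Proof of (2.3).** Let $\Delta$ denote the increment between times $t$ and $t+\tau$. Put $\xi=\int_t^{t+\tau}u$, so that $\xi_x=\Delta v$. Write $v^\tau=v(t+\tau)$ and $\Delta\rho=\tilde\rho\,\Delta\phi$. By (1.2), the functions $g^\tau=\Delta\phi+E\xi$ and $j^\tau=\Delta E+\rho\xi$ satisfy
$$g^\tau_x+v^\tau j^\tau=\xi(E_x+v^\tau\rho),\qquad j^\tau_x+v^\tau\tilde\rho g^\tau=\xi(\rho_x+v^\tau\tilde\rho E).$$
Multiply by $j^\tau$ and $g^\tau$ respectively, add, and integrate. This gives $\|(g^\tau,j^\tau)\|_{H^1}=O(\tau)$, with a constant depending on the solution. So $\phi$ and $E$ are Lipschitz. Divide by $\tau$ and let $\tau\to0$ to obtain (2.3).

**Proof of (2.7).** For a profile $f_c$, let
$$r[f]=-(X'-c)f_c'+c'\partial_cf_c=O(k\mu).$$
Take the entropy inequality for $\frac12u^2-K\log v$ and subtract its affine part at $(\bar v,\bar u)$:
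$$\eta_t+q_x\le UF-\frac{KV^2}{v\bar v^2}\bar v_t-Ur[u]+(p(v)-p(\bar v))r[v].$$
When $v\ge v_*$, the last three terms are $O(k(\eta+\mu^2))$.

**Proof of Lemma 3.2.** The function $\Theta$ is Lipschitz, and $v_t=U_x+\bar u_x$. Hence
$$(v\Theta)_t-(U\Theta)_x=\rho\psi(v\psi_t-U\psi_x)+F(vF_t-UF_x)+O\big(k(1+|w|)s^2\big).$$
By (1.2) and (2.3),
$$v\psi_t-U\psi_x=v\big(a-\bar uF-r[\phi]\big)+U\bar\phi_x,$$
$$vF_t-UF_x=v\big(b-\bar u(\rho-\bar\rho)-r[E]\big)-U+U\bar E_x.$$
So, up to the error allowed in (3.2), the right side of the first display equals $v\rho\psi a+vFb-UF$.

Next, (2.4) gives
$$\psi_x=-vF-V\bar E,\qquad a_x=U-vb-V\bar j,\qquad b_x=-v\rho a-(v\rho-\bar v\bar\rho)\bar g.$$
Hence $(\psi b)_x=-vFb-v\rho\psi a$ up to the same error, which proves (3.2). The last two formulas give (3.3). ∎

## Appendix B. Existence of entropy solutions

This is the splitting argument of [26, 6], written for our class of solutions.

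Consider the system $v_t=u_x$, $u_t+p(v)_x=0$. The shocks in the Riemann problem between $(v_l,u_l)$ and $(v_r,u_r)$ have total strength
$$D=\sum_{i=1,2}(h(\sigma_i)+\sigma_i)_+,\qquad\text{where}\quad \sigma_1-\sigma_2=\sqrt K\log\frac{v_l}{v_r},\quad h(\sigma_1)+h(\sigma_2)=u_l-u_r.$$
Here $h(\sigma)=\sigma$ for $\sigma\le0$, and $h(\sigma)=2\sqrt K\sinh(\sigma/2\sqrt K)$ for $\sigma\ge0$.

For a right-continuous $BV$ function, let $\mathfrak F$ be the supremum of $\sum D$ over consecutive points of a partition. Nishida [24] showed that this functional does not increase in Glimm's scheme. Consequently, $BV$ data with $\inf v>0$ have a global entropy solution with $\mathfrak F(t)\le\mathfrak F(0)$.

We use three further facts.

1. For equal states at $\pm\infty$, $\mathfrak F\simeq TV(u)+TV(\log v)$. Indeed, $D$ bounds the decrease of both $u\pm\sqrt K\log v$, and $D\lesssim|u_l-u_r|+|\log(v_l/v_r)|$.
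2. Since $h'\ge1$, we have $\mathfrak F(v,u+f)\le\mathfrak F(v,u)+2\,TV(f)$.
3. Testing $-(\phi_x/v)_x+v(e^\phi-1)=1-v$ against $\operatorname{sgn}\phi$ gives $TV(E)\le2\|v-1\|_{L^1}$.

Now alternate Nishida's solution on time steps of length $\tau$ with the update $u\mapsto u+\tau E$. Since $v_t=u_x$, the norm $\|v-1\|_{L^1}$ grows at rate at most $TV(u)$. So $\mathfrak F+\|v-1\|_{L^1}\le Ce^{Ct}$, uniformly in $\tau$.

On bounded time intervals, this bounds $v,1/v,u$ in $L^\infty\cap BV$ and $(\phi,E)$ in $H^1$. It also bounds the $L^2$ increment of $(v,u)$ between times $t$ and $t'$ by $C(|t-t'|+\tau)^{1/2}$. Helly's theorem gives a limit as $\tau\to0$. Each update changes an entropy by $\tau E$ times its $u$-derivative, up to $O(\tau^2)$. Hence the limit is an entropy solution. ∎

## References

[1] J. Bae, J. Choi, B. Kwon, *Formation of singularities in plasma ion dynamics*, Nonlinearity 37 (2024).

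[2] J. Bae, S. Cuccagna, M. Maeda, *Conditional asymptotic stability of solitary waves of the Euler–Poisson system on the line*, arXiv:2603.05334.

[3] J. Bae, B. Kwon, *Small amplitude limit of solitary waves for the Euler–Poisson system*, J. Differential Equations 266 (2019).

[4] J. Bae, B. Kwon, *Linear stability of solitary waves for the isothermal Euler–Poisson system*, Arch. Ration. Mech. Anal. 243 (2022).

[5] S. Cordier, P. Degond, P. Markowich, C. Schmeiser, *Travelling wave analysis of an isothermal Euler–Poisson model*, Ann. Fac. Sci. Toulouse Math. 5 (1996).

[6] S. Cordier, Y.-J. Peng, *Système Euler–Poisson non linéaire. Existence globale de solutions faibles entropiques*, RAIRO Modél. Math. Anal. Numér. 32 (1998).

[7] S. Cuccagna, D. Del Santo, M. Maeda, *The virial–Kato method and the asymptotic stability of solitons of the generalized Benjamin, Bona and Mahony equation*, arXiv:2610.41549.

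[8] C. Dafermos, *The second law of thermodynamics and stability*, Arch. Ration. Mech. Anal. 70 (1979).

[10] X. Deng, S. Lafortune, Z. Liu, *Orbital stability of smooth traveling solitary waves to the Fornberg–Whitham equation*, arXiv:2605.19906.

[11] R. DiPerna, *Uniqueness of solutions to hyperbolic conservation laws*, Indiana Univ. Math. J. 28 (1979).

[12] K.-J. Engel, R. Nagel, *One-Parameter Semigroups for Linear Evolution Equations*, Springer, 2000.

[13] I. Gohberg, E. Sigal, *An operator generalization of the logarithmic residue theorem and the theorem of Rouché*, Math. USSR Sb. 13 (1971).

[14] J. Goodman, *Nonlinear asymptotic stability of viscous shock profiles for conservation laws*, Arch. Ration. Mech. Anal. 95 (1986).

[15] M. Haragus, A. Scheel, *Linear stability and instability of ion-acoustic plasma solitary waves*, Physica D 170 (2002).

[16] F. Huang, Z. Wang, *Convergence of viscosity solutions for isothermal gas dynamics*, SIAM J. Math. Anal. 34 (2002).

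[18] M. Kowalczyk, Y. Martel, C. Muñoz, H. Van Den Bosch, *A sufficient condition for asymptotic stability of kinks in general (1+1)-scalar field models*, Ann. PDE 7 (2021).

[19] P. Lax, *Shock waves and entropy*, in Contributions to Nonlinear Functional Analysis, Academic Press, 1971.

[20] Y. Martel, *Linear problems related to asymptotic stability of solitons of the generalized KdV equations*, SIAM J. Math. Anal. 38 (2006).

[22] C. Maulén, C. Muñoz, *On asymptotic stability of stable Good Boussinesq solitary waves*, arXiv:2501.13649.

[23] T. Mizumachi, *Asymptotic stability of lattice solitons in the energy space*, Comm. Math. Phys. 288 (2009).

[24] T. Nishida, *Global solution for an initial boundary value problem of a quasilinear hyperbolic system*, Proc. Japan Acad. 44 (1968).

[26] F. Poupaud, M. Rascle, J.-P. Vila, *Global solutions to the isothermal Euler–Poisson system with arbitrarily large data*, J. Differential Equations 123 (1995).

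[27] R. Sagdeev, *Cooperative phenomena and shock waves in collisionless plasmas*, Rev. Plasma Phys. 4 (1966).

[28] D. Wagner, *Equivalence of the Euler and Lagrangian equations of gas dynamics for weak solutions*, J. Differential Equations 68 (1987).
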